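\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\T}{\mathbb T}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Hypodissipative Navier--Stokes with no-slip walls]{The Uniqueness Threshold for Hypodissipative Navier--Stokes Flows with No-Slip Walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the uniqueness threshold for Leray solutions of the Navier--Stokes equations with dissipation $A^\al$, where $A$ is the no-slip Stokes operator, when the data are smooth in space and the force is $L^p$ in time. If $\al>p/(4p-2)$, Leray solutions are regular and unique for a short time on every smooth bounded domain. If $\al<p/(4p-2)$, a fluid at rest in a two-dimensional channel admits two Leray solutions under one arbitrarily small force. For forces that are continuous in time, the threshold is $1/4$. Uniqueness rests on a commutator estimate for fractional powers of the Stokes operator. Non-uniqueness comes from an infinite sequence of unstable boundary layers.
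\end{abstract}

\maketitle

\section{Introduction}

We study an incompressible fluid in a container $\Omega$ of dimension $d\in\{2,3\}$, which is either a bounded domain with smooth boundary or the periodic channel $\T^{d-1}\times(0,\pi)$. Let $\PP$ be the Leray projection and $A=-\PP\Delta$ the Stokes operator with the no-slip condition. Replacing the viscous term by a fractional power of $A$ gives the hypodissipative Navier--Stokes system
\be\label{NS}
\pa_tu+\PP(u\cdot\na u)+A^\al u=\PP f,\qquad u(0)=u_0,\qquad 0<\al<1.
\ee
The viscosity has been set to one by a change of units. Leray solutions exist for all time. We ask whether they are unique, at least for a short time, when $u_0$ and $f$ are smooth in space.

Without a boundary the answer is yes for every $\al$, and on $\T^2$ it is yes for all time, because a Lipschitz solution exists. A wall destroys this argument. In the channel, with vertical coordinate $z$, the force $\frac{\pi-z}{2}e_1$ drives from rest the shear flow
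\[
u=\sum_{j\ge1}\frac{1-e^{-tj^{2\al}}}{j^{1+2\al}}\sin (jz)\,e_1 .
\]
This flow is not Lipschitz if $\al\le\frac12$, and it lies in $\mathcal D(A^s)$ only for $s<\al+\frac14$. More generally, a tangential force of size $\tau^{-1/p}$ acting for a time $\tau$ produces a velocity $\tau^{1-1/p}$, which drops to zero across a layer of width $\tau^{1/(2\al)}$. The Reynolds number of this layer is $\tau^{2-1/p-1/(2\al)}$. It diverges as $\tau\to0$ exactly when $\al$ is below
\[
\al_p=\frac{p}{4p-2},\qquad\text{so that}\qquad \al_\infty=\tfrac14,\quad\al_2=\tfrac13,\quad\al_1=\tfrac12 .
\]

System \eqref{NS} and its stochastic versions on bounded domains were considered in \cite{Deb,RZZ}. Debbi \cite{Deb} obtains weak solutions and proves uniqueness under an additional condition of Serrin type, and points out that the vorticity argument available on $\T^2$ is obstructed by the boundary. For $\al>\frac12$ the dissipation has higher order than the nonlinearity, and local solutions can be built by the semigroup method of \cite{GM}. To our knowledge, uniqueness for spatially smooth data and forces was undecided for all $\al\le\frac12$. Non-uniqueness of Leray solutions has been obtained from data that are singular in space. Rough initial velocities are used in \cite{CDD,DR} for small $\al$ on $\T^3$, and in \cite{HWY,HQSZ,CIJP} for $\al=1$ in $\mathbb R^3$. Singular forces are used in \cite{ABC}, following \cite{Vis}. The closest results are those of Albritton and Colombo \cite{AC} and of Mengual and Solera \cite{MS}, who treat all $\al<1$ in $\mathbb R^2$ with a force in $L^1_tL^2_x$ that concentrates at a point. In the plane such a force cannot belong to $L^1_tH^m_x$ for large $m$.

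In this paper, we prove that $\al_p$ is the uniqueness threshold for forces in $L^p_tC^\infty_x$. For $\al>\al_p$ and any smooth container, the Leray solution is unique for a short time, satisfies the no-slip condition, and is Lipschitz stable in $L^2$ (Theorem \ref{thm:unique}). For $\al<\al_p$, there are two Leray solutions in the channel with $u_0=0$ and the same arbitrarily small force (Theorem \ref{thm:nonunique}). When $\al<\frac14$ this force is continuous in time together with all its spatial derivatives. The failure occurs already for $d=2$, where the same force produces a unique global classical solution of the Euler equations. It is therefore caused by the interaction of the dissipation with the wall. We do not treat the borderline case $\al=\al_p$.

The proof of uniqueness couples two estimates. The first controls many derivatives along vector fields tangent to the boundary. The second controls one full derivative and gives $|\na u|\lesssim\operatorname{dist}(x,\pa\Omega)^{-1/2}$, a singularity that the dissipation absorbs when $\al>\frac14$. The main tool is a bound on the commutator of $A^\al$ with Lie derivatives. For powers of the Dirichlet Laplacian, commutators with vector fields were estimated through the heat kernel in \cite{CI}, and for negative powers in \cite{AGL}, where powers of the distance to the boundary are absorbed by a Hardy-type inequality, as they are here. Because of the pressure, we work with the resolvent instead. We use conormal spaces as in \cite{MR}, and Lie derivatives that preserve incompressibility as in \cite{Lin}.

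The proof of non-uniqueness has three parts. First, an oscillating shear force prepares infinitely many nested boundary layers, each with an inviscid instability of the kind used in \cite{Gre}. Second, we show that each layer acts as an amplifier. A weak pulse converts a small disturbance of the mean flow into a wave, the layer amplifies the wave, and a second pulse converts it back into a larger disturbance of the mean flow. The gain exceeds every power of the frequency, so the pulses can be generated by a $C^\infty$ force. Third, we pass a disturbance through all the layers, from the thinnest to the thickest. Passing a signal down from infinite frequency is the scheme of the classical counterexamples to unique continuation \cite{Pli}, and cascades of this type appear for the Navier--Stokes equations with singular data in \cite{CP,HQSZ}.

Section \ref{sec:pre} fixes the functional setting, and Section \ref{sec:comm} contains the commutator estimates. Uniqueness is proved in Section \ref{sec:unique} and non-uniqueness in Section \ref{sec:non}. The instability of the layers is established in Appendix \ref{app:inst}, and a linearization lemma in Appendix \ref{app:lin}.

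\section{Preliminaries}\label{sec:pre}

{\bf Stokes Operator.} We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$. Let $H$ be the space of divergence-free $L^2$ fields tangent to $\pa\Omega$, and let $V=H\cap H_0^1=\mathcal D(A^{1/2})$. We use the classical facts that $\PP$ is bounded on each $H^j$ and that $\|w\|_{H^{j+2}}\le C\|Aw\|_{H^j}$ \cite{Tem}. In particular, $\mathcal D(A^2)\subset C^1(\overline\Omega)$. We set
\[
\|v\|_*=\|A^{\al/2}v\|,\qquad S(t)=e^{-tA^\al},\qquad \delta=1-\frac1{4\al}.
\]
Let $\rho\in C^\infty(\overline\Omega)$ be comparable to the distance to $\pa\Omega$. Interpolating Hardy's inequality $\|v/\rho\|\le C\|A^{1/2}v\|$ gives, for $\al>\frac14$,
\be\label{hardy}
\|\rho^{-1/4}v\|\le C\|A^{1/8}v\|\le C\|v\|^{\delta}\|v\|_*^{1-\delta}.
\ee

{\bf Leray Solutions.} Let $f\in L^1(t_0,t_1;L^2)$. A Leray solution is a field $u\in C_w([t_0,t_1];H)\cap L^2(t_0,t_1;\mathcal D(A^{\al/2}))$ such that
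\[
\frac d{dt}(u,\varphi)+(A^{\al/2}u,A^{\al/2}\varphi)=(u\cdot\na\varphi,u)+(f,\varphi)\qquad\text{for all }\varphi\in\mathcal D(A^{\al/2})\cap C^1(\overline\Omega),
\]
and such that $\frac12\|u(t)\|^2+\int_s^t\|u\|_*^2\le\frac12\|u(s)\|^2+\int_s^t(f,u)$ for all $t\ge s$, for $s=t_0$ and for almost every $s$. The Galerkin method, with a basis whose span is dense in the class of test fields, gives a Leray solution for every datum in $H$. In the channel, this solution can be chosen to have any horizontal period shared by the datum and the force. Leray solutions on adjacent time intervals can be concatenated.

Let $v\in W^{1,1}(t_0,t_1;H)\cap L^2(t_0,t_1;\mathcal D(A^2))$ have residual $e=\PP f-\pa_tv-A^\al v-\PP(v\cdot\na v)$. Testing with spectral truncations of $v$ gives the usual relative energy inequality for $w=u-v$:
\be\label{rel}
\frac12\|w(t)\|^2+\int_{t_0}^t\|w\|_*^2\le\frac12\|w(t_0)\|^2+\int_{t_0}^t\big[(e,w)-(w\cdot\na v,w)\big].
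\ee

{\bf Conormal Spaces.} Enumerate as $X_l$ the vector fields $\rho e_i$ and $X_{ij}=\pa_i\rho\,e_j-\pa_j\rho\,e_i$, which are tangent to $\pa\Omega$. Put $Z_l=X_l\cdot\na$. For a word $\beta$ of length $|\beta|$, let $Z^\beta$ be the corresponding product, and define
\[
\|h\|_j^2=\sum_{|\beta|\le j}\|Z^\beta h\|^2,\qquad \|h\|_{s,j}=\sum_{r\le s}\|\na^rh\|_j,\qquad H_j=\{v\in H:\|v\|_j<\infty\}.
\]
Cutoffs depending on $\rho/\eps$ have uniformly bounded $Z$-derivatives, so $C_c^\infty(\Omega)$ is dense for the norm $\|\cdot\|_j$. Integration by parts gives
\be\label{interp}
\|h\|_j^2\le C\|h\|_{j-1}\|h\|_{j+1}.
\ee
The Sobolev embedding, with $\log\rho$ as the normal coordinate, gives $\|\rho^{1/2}h\|_{L^\infty}\le C\|h\|_{0,2}$. Hence, if $v$ vanishes on $\pa\Omega$, then
\be\label{point}
\rho^{1/2}|\na Z^\beta v|+\rho^{-1/2}|Z^\beta v|\le C\|\na v\|_{|\beta|+2}.
\ee
Transport by a divergence-free tangent field $v$ is a conormal derivative:
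\be\label{transport}
v\cdot\na=\sum_l\mathsf a_lZ_l,\qquad \|\mathsf a_l\|_j\le C\|v\|_{j+1},
\ee
and the same bound holds with $L^\infty$ in place of $L^2$. Indeed, with $g=v\cdot\na\rho$,
\[
(\rho+|\na\rho|^2)v=\rho v+\sum_{i,j}\pa_i\rho\,v_jX_{ij}+\frac g\rho\,\rho\na\rho .
\]
Since $\na\cdot v=0$, we have $\sum\pa_i\rho\,\pa_j\rho\,\pa_jv_i=\sum\pa_j\rho\,X_{ij}\cdot\na v_i$. Thus $\na g$ is a combination of $v$ and the $Z_lv$ with smooth coefficients. As $g$ vanishes on $\pa\Omega$, Hardy's inequality gives \eqref{transport}.

{\bf Notation.} The letters $c$ and $C$ denote positive constants whose values are allowed to vary. They may depend on $\Omega$, $\al$, $p$ and the number of derivatives.

\section{Commutator Estimates for the Fractional Stokes Operator}\label{sec:comm}

We replace $Z_l$ by the Lie derivative
\[
\LL_lv=X_l\cdot\na v-v\cdot\na X_l+(\na\cdot X_l)v .
\]
The norm $\|v\|_j$ is equivalent to $\sum_{|\beta|\le j}\|\LL^\beta v\|$. Since $(\LL_lv,\na h)=-(v,\na Z_lh)$, the operator $\LL_l$ preserves the smooth fields in $H$. It also preserves the no-slip condition. All estimates in this section are proved for smooth fields and extend by density.

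\begin{prop}[Local Commutator Estimates]\label{prop:local}
Let $|\beta|=j\ge1$, $s\in\{0,1\}$ and $w\in\mathcal D(A)$. Then
\begin{align*}
\|\PP F\|_{s,j}&\le C\|F\|_{s,j}, & \|[\LL^\beta,\PP]F\|&\le C\|F\|_{j-1},\\
\|w\|_{2,j}&\le C\|Aw\|_j, & \|[\LL^\beta,A]w\|&\le C\|Aw\|_{j-1}.
\end{align*}
\end{prop}

\begin{proof}
Write $F-\PP F=\na h$. Then $[\LL^\beta,\PP]F=-\PP(\LL^\beta\na h-\na Z^\beta h)$, and the expression in parentheses involves only $Z^\gamma\na h$ with $|\gamma|<j$. Hence $\|[\LL^\beta,\PP]F\|_{H^s}\le C\|F-\PP F\|_{s,j-1}$, and the first line follows by induction on $j$. Next,
\[
[\LL^\beta,A]w=-[\LL^\beta,\PP]\Delta w-\PP[\LL^\beta,\Delta]w
\]
has norm at most $C\|w\|_{2,j-1}$. The second line follows by induction from $\|\LL^\beta w\|_{H^2}\le C\|A\LL^\beta w\|$.
\end{proof}

For $\la\ne0$ with $|\arg\la|\le3\pi/4$, put $R_\la=(\la+A)^{-1}$, $J_\la=\la R_\la$ and $G_\la=AR_\la=1-J_\la$.

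\begin{prop}[Resolvent and Semigroup Estimates]\label{prop:res}
Let $|\beta|=j$ and $0\le s\le\frac12$. Uniformly in $\la$,
\be\label{J}
\|[\LL^\beta,J_\la]v\|\le C\|v\|_{j-1},\qquad \|A^s\LL^\beta J_\la v\|\le C\sum_{|\gamma|\le j}\|A^s\LL^\gamma v\|,
\ee
\be\label{quarter}
\|G_\la v\|_j+|\la|^{1/2}\|\na R_\la v\|_j\le C\min\big(\|v\|_j,\ |\la|^{-1/4}\|v\|_{1,j}\big).
\ee
Moreover, $S(t)$ is a bounded analytic semigroup on $H_j$, and for $\al>\frac14$,
\be\label{semi}
\|\na S(t)v\|_j\le C\min\big(t^{-\frac1{2\al}}\|v\|_j,\ t^{-\frac1{4\al}}\|v\|_{1,j}\big),\qquad \|A^\al S(t)v\|_j\le Ct^{-\delta}\|v\|_{1,j}.
\ee
\end{prop}

In \eqref{quarter} and \eqref{semi}, the field $v\in H$ need not vanish on $\pa\Omega$.

\begin{proof}
The identity $[\LL^\beta,R_\la]=-R_\la[\LL^\beta,A]R_\la$ and Proposition \ref{prop:local} give
\be\label{rescomm}
\|A^s[\LL^\beta,J_\la]v\|\le C|\la|^{s}\|G_\la v\|_{j-1}.
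\ee
Taking $s=0$ and using induction, we get $\|G_\la v\|_j\le C\sum_{|\gamma|\le j}\|G_\la\LL^\gamma v\|$. Since $\|G_\la h\|\le C|\la|^{-s}\|A^sh\|$, this proves \eqref{J}. Together with \eqref{rescomm} for $s=\frac12$, it also reduces \eqref{quarter} to the case $j=0$.

In that case, the first bound follows from the spectral theorem. For the second, let $w=R_\la v$ and $\mathcal N=\|Aw\|+|\la|^{1/2}\|\na w\|$. We pair $\la w+Aw=v$ with $Aw$, integrate by parts, and use the trace inequality:
\[
c\,\mathcal N^2\le|(v,\Delta w)|\le C\|v\|_{H^1}\|\na w\|^{1/2}\|Aw\|^{1/2}\le C|\la|^{-1/4}\|v\|_{H^1}\,\mathcal N .
\]

By \eqref{quarter} and Proposition \ref{prop:local}, $A$ is invertible and sectorial of angle at most $\pi/4$ on $H_j$. Therefore $S(t)$ is bounded and analytic there \cite{Haa}. Integrating over the rays $|\arg\zeta|=\pi/4$, we have
\[
S(t)=\frac1{2\pi i}\int e^{-t\zeta^\al}(\zeta-A)^{-1}d\zeta,\qquad A^\al S(t)=\frac1{2\pi i}\int \zeta^{\al-1}e^{-t\zeta^\al}A(\zeta-A)^{-1}d\zeta .
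\]
Inserting \eqref{quarter} gives \eqref{semi}.
\end{proof}

The formula $A^s=c_s\int_0^\infty\la^{s-1}G_\la\,d\la$ and \eqref{quarter} also show that
\be\label{embed}
\|v\|_*\le C\|v\|_{H^1}\qquad\text{for } v\in H\cap H^1,\quad\text{if }\al<\tfrac12 .
\ee

\begin{thm}[Fractional Commutator Estimate]\label{thm:comm}
Let $0<\al<1$, $|\beta|=j\ge1$, $Av\in H_j$ and $\phi\in\mathcal D(A^{\al/2})$. Then
\[
|([\LL^\beta,A^\al]v,\phi)|\le C\|A^\al v\|_{j-1}\|\phi\|^{3/4}\|\phi\|_*^{1/4}.
\]
\end{thm}

\begin{proof}
Let $\mathcal C=[\LL^\beta,A]$. Then $[\LL^\beta,G_\la]=J_\la\mathcal CR_\la=\mathcal CR_\la-G_\la\mathcal CR_\la$. Integrating in $\la$ gives
\[
([\LL^\beta,A^\al]v,\phi)=(\mathcal CA^{\al-1}v,\phi)-c_\al\int_0^\infty\la^{\al-1}(\mathcal CR_\la v,G_\la\phi)\,d\la .
\]
By Proposition \ref{prop:local}, the first term is at most $C\|A^\al v\|_{j-1}\|\phi\|$. The same proposition and the moment inequality for $A$ on $H_{j-1}$ give
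\[
\|\mathcal CR_\la v\|\le C\|A^{1-\al}R_\la A^\al v\|_{j-1}\le C(1+\la)^{-\al}\|A^\al v\|_{j-1}.
\]
Since $\|G_\la\phi\|\le C(1+\la)^{-\al/8}\|A^{\al/8}\phi\|$, the integral converges. We conclude with $\|A^{\al/8}\phi\|\le\|\phi\|^{3/4}\|\phi\|_*^{1/4}$.
\end{proof}

\section{Existence and Uniqueness Above the Threshold}\label{sec:unique}

\begin{thm}\label{thm:unique}
Let $1\le p\le\infty$ and $\al_p<\al<1$. There exist $m\in\mathbb N$ and $q>2$ such that for every $M>0$ there is $T>0$ with the following property. If $u_0\in V$ and
\[
\|u_0\|_{H^{m+2}}+\|f\|_{L^p(0,T;H^m)}\le M,
\]
then \eqref{NS} has exactly one Leray solution $u$ on $[0,T]$. It satisfies
\[
u\in W^{1,1}(0,T;H)\cap L^q(0,T;V),\qquad\rho^{1/2}\na u\in L^q(0,T;L^\infty).
\]
Every Leray solution $u'$ with data $u_0'\in H$ and $f'\in L^1(0,T;L^2)$ obeys
\be\label{stab}
\sup_{[0,T]}\|u'-u\|\le C\big(\|u_0'-u_0\|+\|f'-f\|_{L^1(0,T;L^2)}\big).
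\ee
\end{thm}

\begin{proof}
The hypothesis says that $1/p<2\delta$, and we have $0<\delta<\frac34$. We can therefore choose $q$, and then an integer $n\ge6$, such that
\[
\max\Big(0,\frac1p-\delta\Big)<\frac1q<\min\Big(\delta,\frac12\Big),\qquad \frac{\theta}{4\al}<\delta-\frac1q,\quad\text{where }\theta=\frac4{n-1}.
\]
Put $m=2n$ and assume $T\le1$. For $\la>0$ and $J=J_\la$, consider the regularized system
\be\label{reg}
\pa_tu+A^\al u=J\PP(f-F),\qquad F=v\cdot\na v,\quad v=Ju,\qquad u(0)=u_0 .
\ee
By \eqref{point} and Hardy's inequality, $\|F\|_m\le C\|\na v\|_m^2\le C_\la\|u\|_m^2$. A contraction argument therefore gives a solution with $Au\in C_tH_m$ and $\pa_tu\in L^1_tH_m$, which continues as long as $\|u\|_m$ is bounded. Define
\[
E^2=\sum_{|\beta|\le m}\|\LL^\beta u\|^2,\qquad D^2=\sum_{|\beta|\le m}\|\LL^\beta u\|_*^2,\qquad Y=\|\na u\|_{n+4}.
\]
By \eqref{J}, the same quantities for $v$ are at most $CE$, $CD$ and $CY$. From now on, all constants are independent of $\la$.

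\medskip
{\bf Step 1. Product estimates.} By \eqref{point} and \eqref{transport},
\be\label{low}
\rho^{1/2}|\na Z^\gamma v|+\rho^{-1/2}|Z^\gamma v|\le CY\quad(|\gamma|\le n+2),\qquad |Z^\gamma\mathsf a_l|\le CY\quad(|\gamma|\le n+1).
\ee
We claim that
\be\label{F}
\|F\|_{m-1}\le CYE,\qquad\|F\|_{1,n}\le CY^2.
\ee
For the first bound, differentiate $F=\sum\mathsf a_lZ_lv$ and place the factor with fewer derivatives in $L^\infty$. For the second, write $\na F=\sum(\rho\na\mathsf a_l)\rho^{-1}Z_lv+\mathsf a_l\na Z_lv$ and use \eqref{low} with Hardy's inequality.

For $|\beta|\le m$, the remainder $\mathcal R=\LL^\beta F-v\cdot\na\LL^\beta v$ is a sum of products of $Z^\gamma v$ and $\na^sZ^{\gamma'}v$ with smooth coefficients, where $s\le1$, $|\gamma|+|\gamma'|\le m$ and $|\gamma'|<m$. If $|\gamma|\le n$, we apply \eqref{low} to the first factor and $\rho|\na h|\le\sum|Z_lh|$ to the second. Otherwise $|\gamma'|\le n$, and we apply \eqref{low} to the second factor. In both cases,
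\be\label{Rem}
|\mathcal R|\le CY\rho^{-1/2}\sum_{|\gamma|\le m}|\LL^\gamma v|.
\ee

\medskip
{\bf Step 2. The conormal energy.} Apply $\LL^\beta$ to \eqref{reg} and pair with $\phi=\LL^\beta u$. By Proposition \ref{prop:local}, \eqref{J} and \eqref{F},
\[
|(\LL^\beta J\PP F,\phi)|\le|(v\cdot\na\LL^\beta v,J\phi)|+|(\mathcal R,J\phi)|+CYE^2 .
\]
Since $J\phi=\LL^\beta v-[\LL^\beta,J]u$, the first term on the right equals $|(\LL^\beta v,v\cdot\na[\LL^\beta,J]u)|$. The operator $\LL_l[\LL^\beta,J]=[\LL_l\LL^\beta,J]-[\LL_l,J]\LL^\beta$ is bounded from $H_m$ to $H$. By \eqref{transport}, this term is therefore at most $CYE^2$. By \eqref{Rem}, \eqref{hardy} and \eqref{J}, the second term is at most $CYE^{2\delta}D^{2-2\delta}$. Using Theorem \ref{thm:comm} and $E\le CD$, we obtain
\be\label{energy}
\frac12\frac d{dt}E^2+D^2\le C\|A^\al u\|_{m-1}E^{3/4}D^{1/4}+C\|f\|_{H^m}E+CYE^{2\delta}D^{2-2\delta}.
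\ee

To estimate $A^\al u$, we use
\be\label{duhamel}
u(t)=S(t)u_0+J\int_0^tS(t-s)\PP(f-F)(s)\,ds .
\ee
The contribution of $f$ is controlled by \eqref{semi}, because $t^{-\delta}\in L^{8/7}(0,1)$. The contribution of $F$ is controlled by de Simon's theorem \cite{dS}: the generator of a bounded analytic semigroup on a Hilbert space has maximal $L^2$ regularity. With $\mathcal E=\sup_{[0,t]}E+\|D\|_{L^2(0,t)}$, we get
\be\label{maxreg}
\|A^\al u\|_{L^{8/7}(0,t;H_{m-1})}\le CM+C\|Y\|_{L^2(0,t)}\mathcal E .
\ee
We integrate \eqref{energy} and use H\"older's inequality. As $q>\max(2,1/\delta)$, there is $\eps>0$ such that
\be\label{closeE}
\mathcal E^2\le CM^2+CT^\eps\|Y\|_{L^q(0,t)}\,\mathcal E^2 .
\ee

\medskip
{\bf Step 3. The full gradient.} Since $n+4=(1-\theta)n+\theta(m-1)$, estimates \eqref{interp}, \eqref{semi} and \eqref{F} give
\[
\|\na S(t)\PP F\|_{n+4}\le C\big(t^{-\frac1{4\al}}Y^2\big)^{1-\theta}\big(t^{-\frac1{2\al}}YE\big)^\theta .
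\]
It follows from \eqref{duhamel} that
\[
Y(t)\le CM+C\int_0^t(t-s)^{-\frac1{4\al}}\|f\|_{H^m}\,ds+C\int_0^t(t-s)^{-\frac{1+\theta}{4\al}}\,Y(Y+E)\,ds .
\]
By the choice of $q$ and $\theta$, the first convolution maps $L^p$ to $L^q$ and the second maps $L^{q/2}$ to $L^q$. Each gains a positive power of $T$. Decreasing $\eps$ if necessary, we find
\be\label{closeY}
\|Y\|_{L^q(0,t)}\le CT^\eps\big(M+\|Y\|_{L^q(0,t)}^2+\mathcal E^2\big).
\ee
For $T=T(M)$ small, \eqref{closeE}, \eqref{closeY} and a continuity argument give $\mathcal E\le CM$ and $\|Y\|_{L^q}\le1$ on $[0,T]$.

By \eqref{maxreg} and \eqref{F}, the derivatives $\pa_tu$ are uniformly integrable in time with values in $H$. The Aubin--Lions--Simon lemma lets us pass to the limit $\la\to\infty$ along a sequence. The limit $u$ lies in $W^{1,1}(0,T;H)$, solves \eqref{NS} almost everywhere in time, and satisfies $\|Y\|_{L^q}\le1$. It obeys the energy equality, and \eqref{point} gives the stated regularity.

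\medskip
{\bf Step 4. Uniqueness.} Apply \eqref{rel} to $u'$ and $v=J_\la^2u$, and let $w=u'-v$. By \eqref{J}, \eqref{point} and \eqref{hardy},
\[
|(w\cdot\na v,w)|\le CY\|\rho^{-1/4}w\|^2\le\|w\|_*^2+CY^{1/\delta}\|w\|^2 .
\]
Gr\"onwall's inequality gives $\sup\|w\|\le C(\|w(0)\|+\|e\|_{L^1L^2})$, where
\[
e=\PP f'-J_\la^2\PP f+J_\la^2\PP(u\cdot\na u)-\PP(v\cdot\na v).
\]
As $\la\to\infty$, we have $v\to u$ in $L^2(0,T;V)$. Also $\|v\cdot\na v-u\cdot\na u\|\le CY\|\na(v-u)\|$. Hence $e\to\PP(f'-f)$ in $L^1(0,T;H)$. This proves \eqref{stab}, and uniqueness follows.
\end{proof}

\section{Non-Uniqueness Below the Threshold}\label{sec:non}

\begin{thm}\label{thm:nonunique}
Let $\Omega=\T^{d-1}\times(0,\pi)$, $1\le p\le\infty$, $0<\al<\al_p$ and $T>0$. There is a force $f$, belonging to $L^p(0,T;C^m(\overline\Omega))$ for every $m$, for which \eqref{NS} has two distinct Leray solutions with $u_0=0$. The force is smooth in space and time except at one instant, and any one of these norms can be made arbitrarily small. If $\al<\frac14$, then $f\in C([0,T];C^m(\overline\Omega))$ for every $m$.
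\end{thm}

Planar Leray solutions are also three-dimensional ones, so we take $d=2$, with coordinates $(x,z)$ and $\na^\perp=(-\pa_z,\pa_x)$. Throughout this section $\al<\frac12$. We identify a function $R(z)$ with the shear flow $R(z)e_1$, and we write $\langle\cdot\rangle$ for the average in $x$. The linearization of \eqref{NS} at a field $v$ is
\be\label{lin}
\pa_tw+A^\al w=L_vw,\qquad L_vw=-\PP(v\cdot\na w+w\cdot\na v).
\ee
The next two results are proved in Appendices \ref{app:lin} and \ref{app:inst}, respectively.

\begin{lemma}[Linearization]\label{lem:lin}
Let $v$ be smooth on $[t_0,t_1]\times\overline\Omega$ with values in $\mathcal D(A^2)$, where $t_1-t_0\le1$. Then \eqref{lin} has a propagator $\Phi_v(t,s)$ on $H$. Its trajectories satisfy the energy identity, and $\|\Phi_v(t,s)\|\le\exp\int_s^t\|\na v\|_{L^\infty}$. Moreover:
\begin{enumerate}
\item[(i)] If $\eps=\int_s^t(1+\|v\|_{C^1})\le1$, then $\|\Phi_v(t,s)y-y\|\le C\eps^\al\|y\|_*$.
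\item[(ii)] Suppose that $v$ solves \eqref{NS}, that $\sup_t\|v\|_{C^3}$ and $\exp\int_{t_0}^{t_1}\|\na v\|_{L^\infty}$ are at most $\Lambda$, and that $\|w_0\|_*\le\eps\le\Lambda^{-2}$. Then every Leray solution $u$ with the same force and with $u(t_0)=v(t_0)+w_0$ satisfies
\[
\int_{t_0}^{t_1}\|u-v\|_*^2\le\Lambda^2\|w_0\|^2,\qquad\|u-v-\Phi_v(\cdot,t_0)w_0\|_{L^2(t_0,t_1;H)}\le C\Lambda^3\eps^{1+\al/32}.
\]
\end{enumerate}
\end{lemma}

\begin{prop}[Unstable Layer]\label{prop:inst}
There exist $U_*\in C_c^\infty(0,\infty)$ and positive constants $c,\gamma,T_*$ and $\eta\le\min(1,\gamma/2)$ with the following property. Let $k\ge1/\eta$ be an integer and let $\omega\ge k^{2\al}/\eta$. Let $U(t,z)$ be a shear flow as in Lemma \ref{lem:lin} such that $|\pa_zU-\omega U_*'(kz)|\le\eta\omega$. Then the restriction of $\Phi_U(t,s)$ to the horizontal frequencies $\pm k$ has norm at least $ce^{\gamma\omega(t-s)}$ whenever $\omega(t-s)\in T_*\mathbb N$.
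\end{prop}

{\bf The Background Flow.} After shifting time, we work on an interval $[-T,T]$. Put
\[
k_n=2^{n^2},\qquad\ell_n=n^3,\qquad\tau_n=k_n^{-2\al},\qquad\omega_n=\ell_n/\tau_n,\qquad a_n=\omega_n/k_n .
\]
These are the frequency, Reynolds number, lifetime, shear rate and amplitude of the $n$th layer. We will use that $\ell_n/\log k_n\to\infty$ and that $\ell_n^{-1}\sum_{i\le n}\ell_i\to\infty$.

For $\varphi\in C_c^\infty(-\infty,0)$, define
\[
\mathsf m(\xi)=\int\varphi(s)e^{s\xi^{2\al}}ds,\qquad\mathsf m_*(\xi)=\frac2\pi\int_0^\infty U_*'(z)\cos(\xi z)\,dz .
\]
A bounded function that annihilates every such $\mathsf m$ vanishes, by uniqueness of the Laplace transform. We can therefore fix $\varphi$ with $\|\mathsf m-\mathsf m_*\|_{L^1(0,\infty)}<\eta/4$. For a large integer $n_0$, set
\[
f_0(t,z)=\frac{\pi-z}2\sum_{n\ge n_0}\frac{a_n}{\tau_n}\varphi\Big(\frac t{\tau_n}\Big)e_1 .
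\]
The $n$th term has $L^p_t$ norm $C\ell_nk_n^{4\al-1-2\al/p}$. The exponent is negative precisely because $\al<\al_p$. Thus $f_0$ is supported in $(-T,0]$ and has the properties required of the force in Theorem \ref{thm:nonunique}.

The force $f_0$ drives from rest a shear flow $U\in C([-T,T];H)$, which solves $\pa_tU+A^\al U=f_0$ and is a Leray solution. For $t\ge0$,
\[
U=\sum_{n\ge n_0}U_n,\qquad U_n(t,z)=a_n\sum_{j\ge1}\mathsf m(j/k_n)e^{-tj^{2\al}}\frac{\sin jz}j .
\]
Since $|\mathsf m(\xi)|\le Ce^{-c\xi^{2\al}}$, we have $|\pa_t^r\pa_z^sU_n|\le C_{r,s}\,a_n(t+\tau_n)^{-r-s/(2\al)}$ for $(r,s)\ne(0,0)$. For large $k$, the cosine series of $U_*'(kz)$ on $(0,\pi)$ is $k^{-1}\sum_{j\ge1}\mathsf m_*(j/k)\cos jz$. Comparing Riemann sums, we find for large $n$ that
\[
|\pa_zU_n-\omega_nU_*'(k_nz)|\le(\eta/3+Ct/\tau_n)\,\omega_n .
\]
Fix $\sigma>0$ so small that $5C\sigma\le\eta/3$, $\,5\sigma(\|U_*'\|_{L^\infty}+1)\le\frac14$ and $c_0:=\gamma\sigma/10\le\frac14$. For $t\ge\sigma\tau_n$, the other layers contribute at most $C\sum_{i<n}\omega_i+Ck_n\sum_{i>n}a_i=o(\omega_n)$ to $\pa_zU$. Hence, for all large $n\ge n_0$, with a threshold and constants independent of $n_0$,
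\be\label{close}
|\pa_zU-\omega_nU_*'(k_nz)|\le\eta\omega_n\ \text{ on }[\sigma\tau_n,5\sigma\tau_n],\qquad\int_{\sigma\tau_n}^{2\sigma\tau_{n-1}}\|\pa_zU\|_{L^\infty}\,dt\le C\ell_n .
\ee
Each derivative of $U$ is bounded by a power of $k_n$ for $t\ge\sigma\tau_n$. Choose $0<z_-<z_+$ with $\operatorname{supp}U_*\subset[z_-,z_+]$, and put
\[
B_n=[z_-/k_n,z_+/k_n],\qquad I_n=[\sigma\tau_n,2\sigma\tau_n],\qquad I_n'=[3\sigma\tau_n,4\sigma\tau_n].
\]

{\bf The Mean Flow.} Suppose that $w$ solves \eqref{lin} with $v=U+b$. Testing with $\sin(jz)e_1$ gives
\be\label{mean}
\langle w\rangle(t)=S(t-s)\langle w\rangle(s)+\int_s^t\!\int_0^\pi\Gamma(t-r,\cdot,z')\langle b_1w_2+b_2w_1\rangle(r,z')\,dz'\,dr,
\ee
where $\Gamma(t,z,z')=\frac2\pi\sum_{j\ge1}je^{-tj^{2\al}}\sin jz\cos jz'$. There is $c_1>0$ such that, for large $n$ and $\sigma\tau_n/2\le t\le5\sigma\tau_n$,
\be\label{kernel}
|\Gamma|\le Ck_n^2,\qquad\Gamma\ge c_1k_n^2\quad\text{if }z\in B_n\text{ and }0\le z'\le2z_+/k_{n+1}.
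\ee
Indeed, in this range $k_n^{-2}\Gamma$ is a Riemann sum that uniformly approximates $\frac2\pi\int_0^\infty\xi e^{-s\xi^{2\al}}\sin(\xi Z)\,d\xi$, with $s=t/\tau_n$ and $Z=k_nz$. This integral is positive for $Z>0$, because $e^{-s\xi^{2\al}}$ is a mixture of Gaussians.

We say that $w_*\in H$ is \emph{$n$-admissible at time $t_*\in I_n$} if it has period $2\pi/k_n$ in $x$ and $w_*=R_*+r$, where $R_*$ is a shear flow and
\[
\|R_*\|\le k_n,\qquad\|r\|\le e^{-\ell_n},\qquad S(t-t_*)R_*\ge1\ \text{ on }B_n\text{ for all }t\in I_n'.
\]

\begin{prop}[Amplification]\label{prop:amp}
Let $n>n_0$ be large, and let $w_*$ be $n$-admissible at time $t_*$. There is a finite combination $b$ of Stokes eigenfunctions of period $2\pi/k_n$, with coefficients in $C_c^\infty(2\sigma\tau_n,5\sigma\tau_n)$, such that
\be\label{small}
\|\pa_t^iA^jb\|\le k_n^{C_{ij}}e^{-c_0\ell_n}\qquad\text{for all }i,j\ge0,
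\ee
and such that $e^{-c_0\ell_n}\Phi_{U+b}(t,t_*)w_*$ is $(n-1)$-admissible at every $t\in I_{n-1}$, with remainder at most $\frac12e^{-\ell_{n-1}}$.
\end{prop}

\begin{proof}
We drop the index from $k_n,\ell_n,\omega_n$, and we set $\beta=e^{-c_0\ell}$. We write $X\preceq Y$ if $X\le k^CY$ for all large $n$, with $C$ independent of $n$, $n_0$, $t_*$ and $w_*$. The number $\beta$ is smaller than every negative power of $k$. Let $\chi$ be the indicator function of $B_n$, and let $\Pi_K$ be the spectral projection onto $\{A\le K\}$. We construct $b$ as the sum of two pulses, and we write $w(t)=\Phi_{U+b}(t,t_*)w_*$.

Let $\HH\subset H$ consist of the fields with period $2\pi/k$ and zero average in $x$. Each $y\in\HH$ is $\na^\perp\psi$, where $\langle\psi\rangle=0$ and $\psi$ vanishes on the walls. For a function $\mu(z)$, define
\[
T_\mu y=\na^\perp(\mu\,\pa_x^{-1}\psi).
\]
The operators $T_\mu$ and $\pa_xT_\mu$ have norm at most $C\|\mu\|_{C^2}$ on $\HH$ and on $\HH\cap V$. By interpolation, the same holds for $\|\cdot\|_*$. For a shear flow $R$, we have
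\be\label{ident}
(L_{T_Ry}R,y)=-\int_\Omega R^2|y|^2,\qquad\big\langle(T_\mu y)_1y_2+(T_\mu y)_2y_1\big\rangle=\mu'\langle\psi^2\rangle .
\ee
Indeed, the first left-hand side equals $\int RR'\psi\psi_z-R\na(R\psi)\cdot\na\psi$. The second equals $-\langle(\mu\pa_x^{-1}\psi)_z\psi_x+\mu\psi\psi_z\rangle$, and we integrate by parts in $x$.

\medskip
{\bf Step 1. Choice of the wave.} Let $\Psi(t,s)$ be the restriction of $e^{-\eta\omega(t-s)}\Phi_U(t,s)$ to $\HH$. Let $\mathsf G$ be the supremum of $\|\Psi(t,s)\|$ over $s\le t$ in $I_n'$. By \eqref{close} and Proposition \ref{prop:inst},
\[
\mathsf G\ge ce^{\gamma(\sigma\ell-T_*)/2}\ge\beta^{-4}.
\]
By \eqref{close}, every trajectory $W$ of $\Psi$ satisfies
\[
\frac12\frac d{dt}\|W\|^2+\|W\|_*^2=-\int_\Omega\pa_zU\,W_1W_2-\eta\omega\|W\|^2\le C\omega\|\chi W_2\|\,\|W\|.
\]
Consequently, if $\|W(t_1)\|\ge2\|W(s)\|$, there is a time $t'\in(s,t_1)$ at which
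\be\label{good}
\tfrac38\|W(t_1)\|^2+\|W(t')\|_*^2\le C\omega\|\chi W_2(t')\|\,\|W(t')\|.
\ee
The operator $L_U$ is bounded on each horizontal frequency, so adjoint trajectories satisfy the same energy identity, with time reversed.

Choose $s_0<t_1$ in $I_n'$ and a unit vector $\phi_1\in\HH$ with $\|\Psi(t_1,s_0)^*\phi_1\|\ge\mathsf G/2$. The adjoint form of \eqref{good} gives a time $s\in(s_0,t_1)$ at which $\phi=\mathsf G^{-1}\Psi(t_1,s)^*\phi_1$ satisfies
\[
\|\phi\|\le1,\qquad\|\phi\|_*\preceq1,\qquad\|\chi\phi\|\succeq1 .
\]

\medskip
{\bf Step 2. From the mean flow to the wave.} Let $R(t)=S(t-t_*)R_*$. Each derivative of $R$ is $\preceq1$ for $t\ge\frac52\sigma\tau_n$. Put
\[
\hat b=-\Pi_KT_{R(s)}\phi,\qquad y=L_{\hat b}R(s)\in\HH .
\]
For $h\in\HH$ we have $\|L_hR\|\le C\|R\|_{C^1}\|\pa_xh\|$, and $\Pi_K$ commutes with $\pa_x$. By \eqref{ident}, uniformly in $K$,
\[
\|y\|\preceq1,\qquad\Big|(y,\phi)-\int_\Omega R(s)^2|\phi|^2\Big|\preceq K^{-\al/2}.
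\]
By admissibility, the integral is at least $\|\chi\phi\|^2$. We take $K$ to be a large fixed power of $k$, so that $(y,\phi)\succeq1$. Each derivative of $\hat b$ is then $\preceq1$, and $\|y\|_*\preceq1$ by \eqref{embed}.

The first pulse is $\beta\kappa(t)\hat b$, where $\kappa\ge0$ is a standard bump function of integral one supported in $(s-\zeta,s)$. Since $L_UR=0$, Duhamel's formula gives
\[
w(s)-R(s)=\Phi_{U+b}(s,t_*)r+\beta\int\kappa(t)\Phi_{U+b}(s,t)L_{\hat b}R(t)\,dt .
\]
By the choice of $\sigma$, the first term has norm at most $e^{\ell/4+1}e^{-\ell}\le\beta^2$. On the support of $\kappa$ we have $\|L_{\hat b}R(t)-y\|\preceq\zeta$. Lemma \ref{lem:lin}(i) now gives
\[
\|w(s)-R(s)-\beta y\|\preceq\beta(\zeta+\beta)^\al,
\]
uniformly for small $\zeta$. We take $\zeta$ to be a large fixed negative power of $k$. Then $W(s)=w(s)-\langle w\rangle(s)$ satisfies
\[
\|W(s)\|\preceq\beta,\qquad(W(s),\phi)\succeq\beta,\qquad\text{and also}\quad\|\langle w\rangle(s)\|\preceq1 .
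\]

\medskip
{\bf Step 3. Growth of the wave.} Let $W(t)=\Psi(t,s)W(s)$. Then $\|W(t)\|\preceq\mathsf G\beta$ on $[s,t_1]$, and
\[
\|W(t_1)\|\ge(W(t_1),\phi_1)=\mathsf G\,(W(s),\phi)\succeq\mathsf G\beta .
\]
By \eqref{good}, there is $t'\in(s,t_1)$ at which $\hat W=W(t')/(\mathsf G\beta)=\na^\perp\hat\psi$ satisfies $\|\hat W\|_*\preceq1$ and $\|\chi\hat W_2\|\succeq1$. We keep $b=0$ on $[s,t']$. Therefore
\[
w(t')=M\hat W+\langle w\rangle(t'),\qquad M=\mathsf G\beta e^{\eta\omega(t'-s)}\ge\beta^{-3},\qquad\|\langle w\rangle(t')\|\preceq1 .
\]
We have $A\ge j^2$ on the horizontal frequency $j$. Splitting $\hat W_2=\hat\psi_x$ at a frequency $K_1$ gives $\|\chi\hat W_2\|\le K_1\|\chi\hat\psi\|+K_1^{-\al}\|\hat W\|_*$. Taking $K_1$ to be a large power of $k$, we deduce that $\|\chi\hat\psi\|\succeq1$.

\medskip
{\bf Step 4. From the wave to the mean flow.} Choose a smooth $\mu$ with $\mu'\ge\chi$, $\operatorname{supp}\mu'\subset[0,2z_+/k]$ and $\|\mu\|_{C^2}\preceq1$. Then
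\[
\Sigma=\mu'\langle\hat\psi^2\rangle\ge0,\qquad Q=\int_0^\pi\Sigma\,dz\succeq1 .
\]
The second pulse is $\beta'\kappa'(t)\hat b'$, where $\kappa'\ge0$ is a standard bump function of integral one supported in $(t',t'+\zeta')$, and
\[
\hat b'=\Pi_{K'}T_\mu\hat W,\qquad\beta'=\frac2{c_1k_{n-1}^2\beta MQ}\preceq\beta^2 .
\]
Uniformly in $K'$, we have $\|\hat b'\|\preceq1$ and $\|\hat b'-T_\mu\hat W\|\preceq(K')^{-\al/2}$. Once $K'$ is fixed as a power of $k$, Lemma \ref{lem:lin}(i) gives $\|w(t)-M\hat W\|\preceq1+M(\zeta'+\beta)^\al$ during the pulse. We choose first $K'$ and then $1/\zeta'$ as large fixed powers of $k$. By \eqref{ident}, we obtain
\[
\big\|M^{-1}\langle\hat b_1'w_2+\hat b_2'w_1\rangle-\Sigma\big\|_{L^1(0,\pi)}\le Q/n\qquad\text{during the pulse}.
\]
Insert this into \eqref{mean}, starting at time $t'$, and use \eqref{kernel} with $n-1$ in place of $n$. Let $\sigma\tau_{n-1}\le t\le4\sigma\tau_{n-1}$. The contribution of $\Sigma$ is at least $2/\beta$ on $B_{n-1}$, and it is at most $C/\beta$ in absolute value everywhere. The error contributes at most $C/(n\beta)$, and the free evolution of $\langle w\rangle(t')$ is $\preceq1$ in $L^\infty$. Hence
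\[
\beta\langle w\rangle(t)\ge1\ \text{ on }B_{n-1},\qquad\beta\,|\langle w\rangle(t)|\le C .
\]

\medskip
{\bf Step 5. Decay of the wave.} After time $5\sigma\tau_n$ we have $b=0$. The mean then evolves by $S(t)$, while $w-\langle w\rangle$ is damped at a rate at least $k^{2\al}$. By \eqref{close}, for $t\in I_{n-1}$,
\[
\|w(t)-\langle w\rangle(t)\|\le2k\exp\big(C\ell-\tfrac\sigma2k^{2\al}\tau_{n-1}\big)\le\tfrac12e^{-\ell_{n-1}},
\]
because $k^{2\al}\tau_{n-1}=2^{2\al(2n-1)}$. Thus $\beta w(t)$ is $(n-1)$-admissible, with shear part $\beta\langle w\rangle(t)$. Finally, \eqref{small} holds because $K$, $K'$, $1/\zeta$ and $1/\zeta'$ are fixed powers of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
If $b$ is given by Proposition \ref{prop:amp}, then $U+b$ solves \eqref{NS} with force $f_0+h[b]$, where
\[
h[b]=\pa_tb+A^\al b+U\cdot\na b+b\cdot\na U+b\cdot\na b .
\]
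By \eqref{small}, the space-time $C^m$ norm of $h[b]$ is at most $k_n^{C_m}e^{-c_0\ell_n}$. This is summable in $n$ for every $m$.

\medskip
{\bf Step 1. Finitely many layers.} Put $s_n=\exp(-c_0\sum_{i\le n}\ell_i)$, so that $s_{n-1}=e^{c_0\ell_n}s_n$. Fix $N>n_0$. We construct a Leray solution $u^N$ and times $t_n\in I_n$, for $n=N,N-1,\dots,n_0$, such that
\be\label{induct}
u^N(t_n)=U(t_n)+s_nw_n,\qquad w_n\text{ is $n$-admissible at }t_n,\qquad\|w_n\|_*\le e^{C_1\ell_n}.
\ee
By \eqref{kernel}, we may start with $t_N=\sigma\tau_N$ and $w_N=c_1^{-1}k_N^{-2}\Gamma(t_N,\cdot,0)$.

Assume \eqref{induct} for some $n>n_0$, and let $b_n$ be given by Proposition \ref{prop:amp}. Continue $u^N$ from $t_n$ as a Leray solution of period $2\pi/k_n$ with force $h[b_n]$. We apply Lemma \ref{lem:lin}(ii) on $[t_n,2\sigma\tau_{n-1}]$ with
\[
v=U+b_n,\qquad\Lambda=e^{C\ell_n},\qquad\eps=s_ne^{C_1\ell_n}.
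\]
This is allowed for large $n$, since $s_n\le e^{-c_0n^4/4}$. On $I_{n-1}$ we have $v=U$. The mean square of $\|u^N-U\|_*$ over $I_{n-1}$ is at most $(s_ne^{C_2\ell_n})^2$, where $C_2$ does not depend on $C_1$, because $\|w_n\|\le2k_n$. The mean square of $\|u^N-U-s_n\Phi_v(\cdot,t_n)w_n\|$ over $I_{n-1}$ is at most
\be\label{err}
\big(e^{C_3\ell_n}s_n^{1+\al/32}\big)^2\le\big(\tfrac14s_{n-1}e^{-\ell_{n-1}}\big)^2 .
\ee
By Chebyshev's inequality, there is $t_{n-1}\in I_{n-1}$ at which both norms are at most twice their root mean square. We fix $C_1=2C_2$ and then take $n_0$ large. Proposition \ref{prop:amp} now gives \eqref{induct} for $n-1$.

After $t_{n_0}$ we keep the solution of the last stage up to time $2\sigma\tau_{n_0}$, and we then continue it to time $T$ without force. The shear part of an $n_0$-admissible field has norm at least $ck_{n_0}^{-1/2}$. By \eqref{err}, there is $c_2>0$, independent of $N$, such that
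\be\label{sep}
\|u^N-U\|_{L^2(I_{n_0};H)}\ge c_2 .
\ee

\medskip
{\bf Step 2. Infinitely many layers.} Let $b^N=\sum_{n_0<n\le N}b_n$. The pulses have disjoint supports in time. They depend on $N$, but the bounds \eqref{small} do not. Along a subsequence, $b^N\to b$ in $C^m([-T,T];\mathcal D(A^m))$ for every $m$, and $h[b^N]\to h[b]$ in $C^\infty([-T,T]\times\overline\Omega)$. The limit $b$ vanishes for $t\le0$ and on $I_{n_0}$. The force $f=f_0+h[b]$ has all the stated properties, and $U+b$ is a Leray solution with this force that starts from rest.

The fields $u^N$ are bounded in the energy space, and the functions $(u^N,\varphi)$ are equicontinuous for each test field $\varphi$. A further subsequence therefore converges, weakly at each $t>0$ and strongly in $L^2_{\rm loc}((0,T];H)$. Since $u^N(t_N)\to U(0)$ strongly in $H$, the limit $u$ is a Leray solution on $[0,T]$ with datum $U(0)$ and force $f$. Extend it by $U$ to $[-T,0]$. By \eqref{sep}, $u$ differs from $U+b$ on $I_{n_0}$.
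\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:inst}: Unstable Layer}\label{app:inst}

{\bf Step 1. An inviscid eigenvalue.} Let $\mathcal X=\{\na^\perp(\psi(z)e^{ix}):\psi\in H_0^1(0,\infty)\}$, with the $L^2$ norm, and let $\mathsf P$ be the orthogonal projection onto $\mathcal X$. For a real, compactly supported $U_*\in H_0^1(0,\infty)$, the linearized Euler operator is
\[
Lw=-\mathsf P(iU_*w)+\mathsf Kw,\qquad\mathsf Kw=-\mathsf P(U_*'w_2e_1).
\]
The first part is bounded and skew-adjoint. Since $w_2=i\psi e^{ix}$, the operator $\mathsf K$ is compact, and $\|L\|\le C\|U_*\|_{H^1}$. At a general wavenumber $\nu$, the number $-i\nu\mathsf c$ is an eigenvalue if Rayleigh's equation
\[
(U_*-\mathsf c)(\psi''-\nu^2\psi)=U_*''\psi
\]
has a nonzero solution in $H_0^1(0,\infty)$.

We use Rayleigh's method of broken-line profiles \cite{DRe}. Take $U_*=(1-|z-1|)_+$, so that $U_*''=-2\delta_1+\delta_2$ on $(0,\infty)$. Look for $\psi''-\nu^2\psi=q_1\delta_1+q_2\delta_2$. With $g_{ij}=\nu^{-1}\sinh(\nu i)e^{-\nu j}$ for $i\le j$, the equation says that $\mathsf c$ is an eigenvalue of
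\[
\begin{pmatrix}1-2g_{11}&-2g_{12}\\ g_{12}&g_{22}\end{pmatrix}.
\]
As $\nu$ runs from $0$ to $\infty$, the difference $1-2g_{11}-g_{22}$ runs from $-3$ to $1$. Where it vanishes, $\mathsf c=g_{22}\pm i\sqrt2\,g_{12}$. After rescaling $z$, we may assume that $\nu=1$. The spectrum of $L$ off the imaginary axis consists of isolated eigenvalues of finite multiplicity. These persist under small perturbations of $U_*$ in $H^1$, so we may take $U_*\in C_c^\infty(0,\infty)$.

Choose $\gamma>0$ such that $L$ has spectrum to the right of the line $\{\operatorname{Re}=\gamma\}$ and none on it. Let $\Pi$ be the Riesz projection onto that part of the spectrum. It has finite rank. Fix $T_*$ so large that
\[
\|e^{T_*L}\Pi w\|\ge5e^{\gamma T_*}\|\Pi w\|,\qquad\|e^{T_*L}(1-\Pi)w\|\le e^{\gamma T_*}\|w\|.
\]

\medskip
{\bf Step 2. An invariant cone.} Rescale space by $k$ and time by $\omega$, and extend fields by zero to $z>\pi k$. A complex solution of \eqref{lin} at frequency $k$ becomes a curve in $\mathcal X$. It solves \eqref{lin} in the channel of width $\pi k$, with viscosity $k^{2\al}/\omega\le\eta$, around a profile $\tilde U$ with $\tilde U(t,0)=0$ and $|\pa_z\tilde U-U_*'|\le\eta$. We claim that, if $\eta$ is small and $\|w(0)\|\le2\|\Pi w(0)\|$, then
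\be\label{cone}
\|w(T_*)\|\le2\|\Pi w(T_*)\|,\qquad\|\Pi w(T_*)\|\ge e^{\gamma T_*}\|\Pi w(0)\|.
\ee
Otherwise there are counterexamples $w^j$ with $\eta_j\to0$, $\|w^j(0)\|=1$ and $w^j(0)\rightharpoonup w^0$. As $\Pi$ has finite rank, $\|\Pi w^0\|\ge\frac12$. Test the equation with $\varphi=\na^\perp(\psi e^{ix})$, where $\psi\in C_c^\infty(0,\infty)$. In every sufficiently wide channel, $\|A^\al\varphi\|\le\|\varphi\|+\|\Delta\varphi\|$, so the viscous term tends to zero. Such fields are dense in $\mathcal X$ and $L$ is bounded. Therefore $w^j(t)\rightharpoonup e^{tL}w^0$ for each $t\in[0,T_*]$.

The energy identity gives
\[
\|w^j(T_*)\|^2\le1+2\int_0^{T_*}\operatorname{Re}(\mathsf Kw^j,w^j)\,dt+C\eta_j .
\]
By compactness of $\mathsf K$, the right-hand side converges to $1+\|e^{T_*L}w^0\|^2-\|w^0\|^2$. Let $P=\|\Pi e^{T_*L}w^0\|\ge\frac52e^{\gamma T_*}$. Then $\|\Pi w^j(T_*)\|\to P$ and $\|\Pi w^j(0)\|\to\|\Pi w^0\|\le\frac15e^{-\gamma T_*}P$. Moreover,
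\[
\limsup_{j\to\infty}\|w^j(T_*)\|\le1+e^{\gamma T_*}+P<2P .
\]
So \eqref{cone} holds for large $j$, which is a contradiction.

The open cone $\{\|w\|<2\|\Pi w\|\}$ contains a compactly supported field, and this field fits in the channel when $\eta$ is small. Iterating \eqref{cone} from it proves the proposition with $c=1/(2\|\Pi\|)$. \qed

\section{Proof of Lemma \ref{lem:lin}: Linearization}\label{app:lin}

We first show that, for $\la\ge1$ and $J=J_\la$,
\be\label{fried}
\|[J,L_v]w\|\le C\|v\|_{C^3}\la^{-\al/4}\|w\|_* .
\ee
Write $L_v=-\LL-\mathcal B$, where $\LL w=v\cdot\na w-w\cdot\na v$ and $\mathcal Bw=2\PP(w\cdot\na v)$. The operator $\LL$ is the Lie derivative along the tangent field $v$. The proofs of Proposition \ref{prop:local} and \eqref{rescomm} give $\|[J,\LL]w\|\le C\|v\|_{C^3}\|G_\la w\|$, and $\|G_\la w\|\le\la^{-\al/2}\|w\|_*$. Next, $[J,\mathcal B]=\mathcal BG_\la-G_\la\mathcal B$. The operator $G_\la\mathcal B$ has norm at most $C\|v\|_{C^1}$ on $H$. By \eqref{quarter}, it has norm at most $C\|v\|_{C^2}\la^{-1/4}$ from $V$ to $H$. Interpolation gives \eqref{fried}.

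The Galerkin method gives solutions of \eqref{lin} in $L^\infty H\cap L^2\mathcal D(A^{\al/2})$. For any such solution, apply $J$ to the equation, pair with $Jw$, and let $\la\to\infty$. By \eqref{fried}, we obtain the energy identity. Uniqueness and the bound on $\Phi_v$ follow.

For (i), let $y\in V$. Then $\Phi_v(t,s)y-y=\int_s^t\Phi_v(t,r)(L_v-A^\al)y\,dr$ has norm at most $C\eps\|\na y\|$, since $\al<\frac12$. The operator $\Phi_v(t,s)-1$ is also bounded on $H$, and we interpolate.

For (ii), the first bound follows from \eqref{rel} and Gr\"onwall's inequality. The linear solution $y=\Phi_v(\cdot,t_0)w_0$ satisfies the same bound, and $\|y\|\le C\Lambda\eps$. Take $\la=\eps^{-1/8}$ and $W=J^2y$. Then
\[
\|W\|_{C^1}\le C\la^2\|y\|\le C\Lambda\eps^{3/4}\le C .
\]
The residual of $v+W$ is $e=-[J^2,L_v]y-\PP(W\cdot\na W)$. By \eqref{fried},
\[
\|e\|_{L^1H}\le C\Lambda^2\big(\la^{-\al/4}\eps+\eps^{3/2}\big).
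\]
We also have $\|w_0-W(t_0)\|+\|y-W\|_{L^2H}\le C\Lambda\la^{-\al/2}\eps$. Applying \eqref{rel} to $u$ and $v+W$ gives $\sup\|u-v-W\|\le C\Lambda^3\eps^{1+\al/32}$, and the second bound follows. \qed

\end{document}
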